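\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wk}{\rightharpoonup}
\begin{document}
\title{Resolution into radiation and bound states for the $L^{2}$-critical nonlinear Schr{\"o}dinger equation when $d \geq 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} We study the mass critical nonlinear Schr{\"o}dinger equation for arbitrary $u_{0} \in L^{2}(\R^{d})$, $d \geq 5$, with no symmetry and no restriction on the mass. We prove that, outside a set of times of arbitrarily small density, every solution resolves into a free wave and a decoupled sum of weak solutions that emit no radiation. The error tends to zero in $L^{2}$, and the solution may be global or may blow up. The main tool is a scale invariant, time averaged form of the double Duhamel argument of \cite{CKSTT}. The same tool shows that in the defocusing case, and in the focusing case below the ground state, every distributional solution in $L_{t}^{\infty} L_{x}^{2}$ is the Strichartz solution.

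\section{Introduction}
We consider the initial value problem
\begin{equation}\label{nls}
i u_{t} + \Delta u = F(u) = \mu |u|^{4/d} u, \qquad u(0) = u_{0} \in L^{2}(\R^{d}),
\end{equation}
which is defocusing for $\mu = +1$ and focusing for $\mu = -1$. Throughout the paper $d \geq 5$. Write $M(\psi) = \| \psi \|_{L^{2}}^{2}$ for the mass. Let $G$ be the group of unitary operators
$$g \psi(x) = \lambda^{-d/2} e^{i\theta + ix \cdot \xi} \psi \Big(\frac{x - y}{\lambda} \Big), \qquad \lambda > 0, \quad \theta \in \R/2\pi \mathbf{Z}, \quad y, \xi \in \R^{d}.$$
We call $\lambda$ the scale of $g$, and denote by $H$ the subgroup on which $\lambda = 1$. Each $g \in G$ induces a symmetry of $(\ref{nls})$,
$$T_{g} u(t,x) = \lambda^{-d/2} e^{i\theta + ix \cdot \xi - it|\xi|^{2}} u \Big(\frac{t}{\lambda^{2}}, \frac{x - y - 2t\xi}{\lambda} \Big).$$
Two sequences $g_{n}, g_{n}' \in G$ are \emph{asymptotically orthogonal} if $g_{n}^{-1} g_{n}'$ leaves every compact set. In that case $\la g_{n} \psi, g_{n}' \psi' \ra \rightarrow 0$ for all $\psi, \psi' \in L^{2}$. The letter $p$ always denotes the exponent
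\begin{equation}\label{p}
p = \frac{2d}{d + 4} \in (1,2), \qquad \text{for which} \qquad \| F(\psi) \|_{L^{p}} = \| \psi \|_{L^{2}}^{1 + 4/d}.
\end{equation}

\begin{definition}
A weak solution on an interval $I$ is a weakly continuous map $u : I \rightarrow L^{2}$ that solves $iu_{t} + \Delta u = F(u)$ in distributions. It is a strong solution if it also lies in $C_{t}^{0} L_{x}^{2} \cap L_{t,x}^{2(d + 2)/d}$ on compact subintervals.
\end{definition}

By $(\ref{p})$, any distributional solution in $L_{t}^{\infty} L_{x}^{2}$ is a weak solution after a change on a null set of times.

\begin{theorem}\label{local}
Every $u_{0} \in L^{2}$ generates a unique maximal strong solution. Its mass is constant. On compact subintervals of the lifespan it depends continuously on $u_{0}$ in $C_{t}^{0} L_{x}^{2}$.
\end{theorem}

\emph{Proof:} See \cite{CW}. $\Box$

Let $Q$ be the positive, radial, decaying solution of $\Delta Q - Q + Q^{1 + 4/d} = 0$. Dodson settled the long time behavior in the range of masses where there are no solitary waves.

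\begin{theorem}\label{dodson}
If $\mu = +1$, or if $\mu = -1$ and $M(u_{0}) < M(Q)$, then the strong solution is global and $e^{-it\Delta} u(t)$ converges in $L^{2}$ as $t \rightarrow \pm \infty$.
\end{theorem}

\emph{Proof:} See \cite{D1} for $\mu = +1$ and \cite{D2} for $\mu = -1$. $\Box$

The solution $e^{it} Q$ shows that this fails for larger masses. The expected replacement is soliton resolution.

\begin{conjecture}\label{conj}
Toward the end of its lifespan, a solution to $(\ref{nls})$ is the sum of a free wave, finitely many asymptotically orthogonal solitary waves, and an error that tends to zero in $L^{2}$.
\end{conjecture}

The conjecture makes two assertions. The first is that all the mass that is not radiated lies in localized bubbles which themselves do not radiate. The second is that such bubbles are solitary waves. The profile decomposition \cite{BV} does not give the first assertion, because its remainder is small only in a Strichartz norm and may carry mass.

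For $H^{1}$ data, Nawa \cite{N} extracted limiting profiles at the finest blowup scale. Merle and Rapha{\"e}l \cite{MR} obtained a resolution for blowup solutions with mass close to $M(Q)$, and conjectured that in general the mass concentrates at finitely many points. That conjecture was recently proved for $H^{1}$ data in \cite{MD}. It concerns the location of the concentrated mass rather than its shape. Other results above the ground state include \cite{Fan} and \cite{KK}.

The closest precedent for the present paper is Tao's compact attractor \cite{T1}. It proves a form of the first assertion for $d \geq 5$, for powers strictly between the mass critical and energy critical ones, and for global solutions that are assumed to be bounded in $H^{1}$. Those hypotheses fix a length scale. For the energy critical wave equation a full resolution along a sequence of times is known for bounded solutions \cite{DJKM}.

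Here we prove a form of the first assertion for $(\ref{nls})$, assuming only that $u_{0} \in L^{2}$.

\begin{definition}
A bound state is a weak solution $\phi \in L_{t}^{\infty} L_{x}^{2}(\R \times \R^{d})$ such that $e^{-it\Delta} \phi(t) \wk 0$ in $L^{2}$ as $t \rightarrow +\infty$ and as $t \rightarrow -\infty$.
\end{definition}

Solitary waves are bound states.

\begin{definition}
Let $0 < t < T \leq \infty$. Put $I_{t} = [0,t]$ if $T = \infty$, $I_{t} = [t,T)$ if $T < \infty$, and $\ell(t) = |I_{t}|$. The upper density of $E \subset [0,T)$ is $\limsup_{t \rightarrow T} |E \cap I_{t}|/\ell(t)$.
\end{definition}

\begin{theorem}\label{main}
Let $d \geq 5$ and $u_{0} \in L^{2}(\R^{d})$. Let $u$ be the strong solution, with maximal forward time $T \in (0,\infty]$. Then $e^{-it\Delta} u(t)$ has a weak limit $u_{+}$ as $t \rightarrow T$. For each $\epsilon > 0$ there is a set $E$ of upper density at most $\epsilon$ with the following property.

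Every sequence $t_{n} \rightarrow T$ with $t_{n} \notin E$ has a subsequence for which there exist $0 \leq J \leq \infty$, nonzero bound states $\phi^{j}$, and pairwise asymptotically orthogonal $g_{n}^{j} \in G$ with scales $\lambda_{n}^{j} \lesssim_{j} \ell(t_{n})^{1/2}$, such that
\begin{equation}\label{res}
\lim_{K \rightarrow J} \lim_{n \rightarrow \infty} \Big\| u(t_{n}) - e^{it_{n} \Delta} u_{+} - \sum_{j = 1}^{K} g_{n}^{j} \phi^{j}(0) \Big\|_{L^{2}} = 0
\end{equation}
and
\begin{equation}\label{massid}
M(u_{0}) = M(u_{+}) + \sum_{j = 1}^{J} M(\phi^{j}(0)).
\end{equation}
\end{theorem}

The complexity of the nonradiative part is bounded in terms of the mass alone. Fix an $L^{2}$ normalized Gaussian $\psi_{0}$, and let $\mathcal A_{R}$ be the set of sums $\sum_{j \leq R} c_{j} g_{j} \psi_{0}$ with $|c_{j}| \leq R$ and $g_{j} \in G$.

\begin{theorem}\label{uniform}
Let $d \geq 5$. For all $m, \epsilon > 0$ there is $R = R(m, \epsilon, d)$ such that, whenever $M(u_{0}) \leq m$, the set
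$$\{ t \in [0,T) : \operatorname{dist}_{L^{2}}(u(t) - e^{it\Delta} u_{+}, \mathcal A_{R}) > \epsilon \}$$
has upper density at most $\epsilon$.
\end{theorem}

Bound states arise as weak limits, so we also need a regularity theory for weak solutions. It extends theorem $\ref{dodson}$ to all solutions in $L_{t}^{\infty} L_{x}^{2}$.

\begin{theorem}\label{weak}
Let $d \geq 5$ and let $z$ be a weak solution on an open interval.

1. If $z$ is continuous in $L^{2}$ at $t_{0}$, then $z$ is a strong solution near $t_{0}$. In particular, solutions are unique in $C_{t}^{0} L_{x}^{2}$.

2. If $\mu = +1$, or if $\mu = -1$ and $M(z(t)) < M(Q)$ for every $t$, then $z$ is a strong solution.
\end{theorem}

\begin{corollary}\label{gap}
Let $\phi$ be a nonzero bound state. Then $\mu = -1$, $M(\phi(t)) \geq M(Q)$ for some $t$, and $\phi$ is strong on a dense open set of times. If $M(\phi(t))$ is constant, then $\phi$ is a global strong solution.
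\end{corollary}

Uniqueness in $C_{t}^{0} L_{x}^{2}$ was proved for radial solutions with $d \geq 5$ by Tao \cite{T2}. See \cite{LZ} for a recent unconditional uniqueness theorem for the cubic equation in $\dot{H}^{1/2}(\R^{3})$, which also uses a double Duhamel argument.

\textbf{Remark:} If $T < \infty$, all the scales in $(\ref{res})$ tend to zero. So every weak-$\ast$ limit of $|u(t_{n})|^{2} dx$ is $|e^{iT\Delta} u_{+}|^{2} dx$ plus a purely atomic measure.

\textbf{Remark:} We do not prove conjecture $\ref{conj}$. We do not classify bound states, remove the exceptional times, or treat $d \leq 4$. Nor do we exclude a bound state that loses mass to finer scales and later regains it. For this reason we cannot assert that $M(\phi^{j}(0)) \geq M(Q)$, and we must allow $J = \infty$.

\textbf{Outline of the Proof.} Up to a negligible error, $M(u(t) - e^{it\Delta} u_{+})$ is the inner product of a Duhamel integral over the past with a Duhamel integral over the future. This pairing was introduced in \cite{CKSTT} and is the basis of \cite{T1}. By $(\ref{p})$ and the dispersive estimate, times $t' < t < t''$ contribute $O(|t' - t''|^{-2})$. The double integral of this bound diverges logarithmically at both ends, as scale invariance requires.

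The new ingredient is a way to sum over the scales. An off-diagonal estimate in the manner of Keel and Tao \cite{KT} shows that the time scale $\tau$ only sees the mass at amplitude about $\tau^{-d/4}$, and sees it to a power larger than one. These masses add up to $M(u)$ at each instant. After averaging in $t$, it follows that at most times the pairing is carried by boundedly many scales. At each of those scales it splits into the corresponding pairings for the weak limits of $u$, and each of those equals the mass of that limit. The profiles therefore account for all of the mass.

\textbf{Outline of the Paper:} The linear estimates are in $\S 2$ and the double Duhamel estimates are in $\S 3$. In $\S 4$ we prove a linear version of $(\ref{res})$ and deduce theorem $\ref{uniform}$. In $\S 5$ we show that the profiles solve $(\ref{nls})$, which completes the proof of theorem $\ref{main}$. Theorem $\ref{weak}$ and its corollary are proved in $\S 6$.

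\section{The linear Schr{\"o}dinger equation}
Let $P_{\leq N}$ be a smooth Fourier cutoff to $|\xi| \leq 2N$ that equals one on $|\xi| \leq N$. Let $P_{> N} = 1 - P_{\leq N}$ and $2^{\ast} = \frac{2d}{d - 2}$.

\textbf{Known Estimates:}

\begin{theorem}\label{known}
For $1 \leq q \leq 2$, $\| e^{it\Delta} \psi \|_{L^{q'}} \lesssim |t|^{-d(1/q - 1/2)} \| \psi \|_{L^{q}}$. For any ball $B$,
\begin{align}
\| e^{it\Delta} \psi \|_{L_{t,x}^{2(d + 2)/d}} + \| e^{it\Delta} \psi \|_{L_{t}^{2} L_{x}^{2^{\ast}}} &\lesssim \| \psi \|_{L^{2}}, \label{str} \\
\| P_{> N} e^{it\Delta} \psi \|_{L^{2}(\R \times B)} &\lesssim_{B} N^{-1/2} \| \psi \|_{L^{2}}. \label{smooth}
\end{align}
Finally, there is an exponent $r_{0} \in (2, 2^{\ast})$ such that, with $\frac{1}{q_{0}} = \frac{1}{r_{0}} + \frac{2}{d}$,
\begin{equation}\label{exotic}
\Big\| \int_{0}^{t} e^{i(t - s)\Delta} f(s) ds \Big\|_{L_{t}^{2} L_{x}^{r_{0}}} \lesssim \| f \|_{L_{t}^{2} L_{x}^{q_{0}}}.
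\end{equation}
\end{theorem}

\emph{Proof:} See \cite{KT} for $(\ref{str})$, \cite{CS} for $(\ref{smooth})$, and \cite{Fo}, \cite{Vi} for $(\ref{exotic})$. $\Box$

\begin{theorem}\label{profile}
Let $r_{n}$ be bounded in $L^{2}$. Along a subsequence there are $g_{n}^{j} \in G$, $t_{n}^{j} \in \R$ and weak limits $\psi^{j}$ of $e^{-it_{n}^{j} \Delta} (g_{n}^{j})^{-1} r_{n}$ such that
$$\lim_{K \rightarrow \infty} \limsup_{n \rightarrow \infty} \Big\| e^{it\Delta} \Big( r_{n} - \sum_{j \leq K} g_{n}^{j} e^{it_{n}^{j} \Delta} \psi^{j} \Big) \Big\|_{L_{t,x}^{2(d + 2)/d}} = 0.$$
\end{theorem}

\emph{Proof:} See \cite{BV}, or section 4 of \cite{KV}. $\Box$

\textbf{Forced Waves:} Most of the argument uses nothing about the nonlinearity except $(\ref{p})$.

\begin{definition}
A forced wave of size $m$ is a pair $(z,f)$, with $z : \R \rightarrow L^{2}$ weakly continuous, such that
$$i z_{t} + \Delta z = f, \qquad \| z \|_{L_{t}^{\infty} L_{x}^{2}} + \| f \|_{L_{t}^{\infty} L_{x}^{p}} \leq m.$$
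We write $v(t) = e^{-it\Delta} z(t)$ and $S_{I} f = \int_{I} e^{-is\Delta} f(s) ds$.
\end{definition}

The integral is taken in distributions. It lies in $L^{2}$, because $v(b) - v(a) = -i S_{[a,b]} f$. Time translations and the maps $T_{g}$ act on forced waves and preserve the size.

\begin{lemma}\label{cook}
For a forced wave of size $m$, a Schwartz function $\psi$, and all $h \in H$,
$$|\la v(b) - v(a), h\psi \ra| \lesssim_{\psi} m \int_{a}^{b} \frac{ds}{1 + s^{2}}.$$
Hence $v(t)$ has weak limits $z^{\pm}$ as $t \rightarrow \pm \infty$.
\end{lemma}

\emph{Proof:} We have $\| e^{is\Delta} h \psi \|_{L^{p'}} = \| e^{is\Delta} \psi \|_{L^{p'}} \lesssim_{\psi} (1 + s^{2})^{-1}$, since $d(\frac{1}{p} - \frac{1}{2}) = 2$. $\Box$

This is Cook's argument; compare \cite{T1}, \cite{T2}. It also shows that the limit $u_{+}$ in theorem $\ref{main}$ exists. We extend $u$ by $e^{it\Delta} u_{0}$ for $t < 0$, and by $e^{it\Delta} u_{+}$ for $t \geq T$ when $T < \infty$. Then $(u, 1_{[0,T)} F(u))$ is a forced wave, and its limits are $u_{0}$ and $u_{+}$.

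\textbf{A Bilinear Estimate:} The next lemma is modelled on lemma 4.1 of \cite{KT}.

\begin{lemma}\label{bilinear}
There is $c = c(d) > 0$ such that $p_{\pm} = p \pm c \in (1,2)$ and the following holds. Let $Y(I) = (L^{p_{-}} + L^{p_{+}})(I \times \R^{d})$. If $I, I' \subset [-2,2]$ are intervals at distance at least one, and $S_{I} f, S_{I'} f' \in L^{2}$, then
$$|\la S_{I} f, S_{I'} f' \ra| \lesssim \| f \|_{Y(I)} \| f' \|_{Y(I')}.$$
\end{lemma}

\emph{Proof:} For test functions, the left side is bounded by a constant times $\| f \|_{L_{t,x}^{q_{1}}} \| f' \|_{L_{t,x}^{q_{2}}}$ when $(\frac{1}{q_{1}}, \frac{1}{q_{2}})$ is one of
$$(1,1), \qquad (\tfrac{1}{2}, \tfrac{1}{2}), \qquad (\tfrac{d + 4}{2(d + 2)}, \tfrac{1}{2}), \qquad (\tfrac{1}{2}, \tfrac{d + 4}{2(d + 2)}).$$
The first case is the dispersive estimate, the second is unitarity, and the others follow from the dual of $(\ref{str})$. By interpolation the bound holds on the convex hull of these points. Since $1 < p < 2$, the point $(\frac{1}{p}, \frac{1}{p})$ is interior to the hull. Choose $c$ so that the hull contains all four points $(\frac{1}{p_{\pm}}, \frac{1}{p_{\pm}})$.

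For general $f$ and $f'$, apply this to $P_{\leq N} f$ and $P_{\leq N} f'$ and let $N \rightarrow \infty$. $\Box$

\textbf{Compactness:}

\begin{lemma}\label{compact}
Given a bounded interval $I$ and $L, \delta > 0$, there is $\eta > 0$ with the following property. If $\| f \|_{L_{t}^{\infty}(L_{x}^{1} \cap L_{x}^{\infty})} \leq L$, $\| r \|_{L^{2}} \leq L$, and $\sup_{h \in H} |\la r, h\psi_{0} \ra| \leq \eta$, then $|\la S_{I} f, r \ra| \leq \delta$.
\end{lemma}

\emph{Proof:} Suppose that $f_{n}, r_{n}$ are counterexamples with $\eta \rightarrow 0$. The functions $h \psi_{0}$ span a dense subspace of $L^{2}$, so $h_{n}^{-1} r_{n} \wk 0$ for all $h_{n} \in H$. Apply theorem $\ref{profile}$. The remainder contributes arbitrarily little to $\la S_{I} f_{n}, r_{n} \ra$ by H{\"o}lder's inequality, so it suffices to treat one profile $g_{n} e^{it_{n} \Delta} \psi$.

We may assume that $\lambda_{n}$, $t_{n}$ and $\lambda_{n}^{2} t_{n}$ have limits, possibly infinite. If $\lambda_{n}$ has a finite nonzero limit and $t_{n}$ is bounded, then $\psi = 0$. Otherwise approximate $\psi$ in $L^{2}$ by a Schwartz function, for which
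$$\| e^{is\Delta} g_{n} e^{it_{n} \Delta} \psi \|_{L^{\infty}} \lesssim \big(\lambda_{n} + \lambda_{n}^{-1} |s + \lambda_{n}^{2} t_{n}| \big)^{-d/2}.$$
This tends to zero for all but at most one $s$. So $\int_{I} \la f_{n}(s), e^{is\Delta} g_{n} e^{it_{n} \Delta} \psi \ra ds \rightarrow 0$ by dominated convergence, a contradiction. $\Box$

\section{Long-time Double Duhamel Estimates}
Let $(z,f)$ be a forced wave of size $m$. Sums over $\tau$ run over $2^{\mathbf{Z}}$. Define
$$f_{t,\tau}(s,x) = \tau^{1 + d/4} f(t + \tau s, \tau^{1/2} x), \qquad b_{\tau}(t) = \| f_{t,\tau} \|_{Y([-2,0])} \| f_{t,\tau} \|_{Y([0,2])}.$$
Let $\mathcal R(I,I') = -\la S_{I} f, S_{I'} f \ra$. By lemma $\ref{bilinear}$ and scaling,
\begin{equation}\label{rect}
|\mathcal R(I,I')| \lesssim b_{\tau}(t) \quad \text{if } I \subset [t - 2\tau, t], \ I' \subset [t, t + 2\tau], \ \operatorname{dist}(I,I') \geq \tau.
\end{equation}
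In particular $|D_{\tau}(t)| \lesssim b_{\tau}(t)$, where
$$D_{\tau}(t) = \mathcal R([t - 2\tau, t - \tau], [t, t + 2\tau]) + \mathcal R([t - \tau, t], [t + \tau, t + 2\tau]).$$

\begin{theorem}\label{double}
If $\sum_{\tau} b_{\tau}(t) < \infty$, then for every dyadic $\sigma$,
\begin{align}
\la v(t) - v(t - \sigma), v(t) - v(t + \sigma) \ra &= \sum_{\tau < \sigma} D_{\tau}(t), \label{dd1} \\
\la v(t) - z^{-}, v(t) - z^{+} \ra &= \sum_{\tau} D_{\tau}(t). \label{dd2}
\end{align}
\end{theorem}

\emph{Proof:} Take $t = 0$ and put
$$\Phi(a,b) = \la v(0) - v(-a), v(0) - v(b) \ra = \mathcal R([-a,0],[0,b]).$$
Then $\Phi(2\tau, 2\tau) - \Phi(\tau,\tau) = D_{\tau}(0)$. For dyadic $a < b$,
\begin{equation}\label{ab}
\Phi(a,b) = \Phi(a,a) + \sum_{a \leq \tau < b} \mathcal R([-a,0],[\tau, 2\tau]),
\end{equation}
and each term of the sum is $O(b_{\tau}(0))$ by $(\ref{rect})$.

Fix $b$ and let $a \rightarrow 0$. The left side of $(\ref{ab})$ and each term of the sum tend to zero by weak continuity. So $\Phi(a,a) \rightarrow 0$ by dominated convergence, which gives $(\ref{dd1})$.

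Next let $b \rightarrow \infty$ in $(\ref{ab})$. We obtain
$$\la v(0) - v(-a), v(0) - z^{+} \ra = \Phi(a,a) + O \Big(\sum_{\tau \geq a} b_{\tau}(0) \Big).$$
Letting $a \rightarrow \infty$ gives $(\ref{dd2})$. $\Box$

We now estimate the sum on average. Let
$$\Theta_{\tau}[f](t) = \int |f(t,x)|^{p} \min \big( \tau^{1 + d/4} |f|, (\tau^{1 + d/4} |f|)^{-1} \big)^{c} dx.$$
Summing a geometric series,
\begin{equation}\label{sum}
\sum_{\tau} \Theta_{\tau}[f](t) \lesssim \| f(t) \|_{L^{p}}^{p}.
\end{equation}
By a change of variables,
\begin{equation}\label{split}
\int_{|f_{t,\tau}| > 1} |f_{t,\tau}(s)|^{p_{-}} dx + \int_{|f_{t,\tau}| \leq 1} |f_{t,\tau}(s)|^{p_{+}} dx = \Theta_{\tau}[f](t + \tau s).
\end{equation}
When $f$ is supported in $[0,T) \times \R^{d}$ and $0 < t < T$, define
$$\theta_{\tau}(t) = \int_{-2}^{2} \Theta_{\tau}[f](t + \tau s) ds, \qquad \N(t) = \sum_{\tau \leq \ell(t)} \theta_{\tau}(t).$$
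One may think of $\N(t)$ as the number of scales that are active near time $t$.

\begin{theorem}\label{average}
Suppose that $f$ is supported in $[0,T) \times \R^{d}$, and let $\beta = p_{+}/2 < 1$. Then
\begin{equation}\label{beta}
\sum_{\tau} b_{\tau}(t)^{\beta} \lesssim_{m} 1 + \N(t), \qquad b_{\tau}(t)^{\beta} \lesssim_{m} (\ell(t)/\tau)^{1/2}.
\end{equation}
The set $\{ \N > A \}$ has upper density $O_{m}(1/A)$.
\end{theorem}

\emph{Proof:} Let $\theta^{-}$ and $\theta^{+}$ be the parts of $\theta_{\tau}(t)$ that come from $s < 0$ and $s > 0$. Both are $O_{m}(1)$, so $(\ref{split})$ gives
$$b_{\tau}(t)^{\beta} \lesssim_{m} (\theta^{-} \theta^{+})^{1/2} \leq \theta_{\tau}(t).$$
By the support condition, one of $\theta^{\pm}$ is $O_{m}(\ell(t)/\tau)$. This proves $(\ref{beta})$.

If $t' \in I_{t}$ then $\ell(t') \leq \ell(t)$. So Fubini's theorem and $(\ref{sum})$ give $\int_{I_{t}} \N \lesssim_{m} \ell(t)$. Now apply Chebyshev's inequality. $\Box$

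In $\S 6$ we will need a homogeneous version.

\begin{theorem}\label{homog}
For any forced wave and any $\sigma > 0$,
$$\int_{\R} |\la v(t) - v(t - \sigma), v(t) - v(t + \sigma) \ra| dt \lesssim_{d} \| f \|_{L_{t}^{2} L_{x}^{p}}^{2}.$$
\end{theorem}

\emph{Proof:} By scaling take $\sigma = 1$. Write $f = a(t) \tilde{f}$ with $a(t) = \| f(t) \|_{L^{p}}$, and split $\tilde{f}$ as in $(\ref{split})$. Since $p_{\pm} < 2$ and $\Theta_{\tau}[\tilde{f}] \leq 1$, H{\"o}lder's inequality in time gives
$$b_{\tau}(t) \lesssim \int_{-2}^{2} a(t + \tau s)^{2} \, \Theta_{\tau}[\tilde{f}](t + \tau s) ds.$$
By $(\ref{sum})$, $\int \sum_{\tau} b_{\tau}(t) dt \lesssim \int a^{2}$. Apply $(\ref{dd1})$. $\Box$

\section{$\sup_{n} \N(t_{n}) < \infty$}
Let $(z_{n}, f_{n})$ be forced waves of size $m$, with $f_{n}$ supported in $[0,T_{n}) \times \R^{d}$. Let $0 < t_{n} < T_{n}$, and let $\ell_{n}$ be the corresponding value of $\ell(t_{n})$. We call the times $t_{n}$ \emph{late} if, for every $K$,
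\begin{equation}\label{late}
\la v_{n}(t_{n}) - z_{n}^{+}, z_{n}^{+} - z_{n}^{-} \ra \rightarrow 0, \qquad \sup_{y} \| e^{it_{n} \Delta} z_{n}^{\pm} \|_{L^{2}(|x - y| \leq K \ell_{n}^{1/2})} \rightarrow 0.
\end{equation}
For a single forced wave, every sequence $t_{n} \rightarrow T$ is late. The first condition is weak convergence. For the second, approximate $z^{\pm}$ by Schwartz functions and note that $\ell(t)^{d/4} (1 + t)^{-d/2} \rightarrow 0$.

\begin{theorem}\label{linear}
Suppose that the $t_{n}$ are late and that $\N_{n}(t_{n})$ is bounded. Let $w_{n} = z_{n}(t_{n}) - e^{it_{n} \Delta} z_{n}^{+}$. Along a subsequence there are $0 \leq J \leq \infty$, pairwise asymptotically orthogonal $g_{n}^{j} \in G$ with $(\lambda_{n}^{j})^{2} \lesssim_{j} \ell_{n}$, and forced waves $(\phi^{j}, f^{j})$ with $\phi^{j}(0) \neq 0$ and $(\phi^{j})^{\pm} = 0$, such that
\begin{equation}\label{wl}
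\big( T_{g_{n}^{j}}^{-1} [z_{n}(t_{n} + \cdot)] \big)(s) \wk \phi^{j}(s) \quad \text{for all } s \in \R,
\end{equation}
and for every finite $K$ with $0 \leq K \leq J$,
\begin{equation}\label{exhaust}
\lim_{n \rightarrow \infty} \Big\| w_{n} - \sum_{j \leq K} g_{n}^{j} \phi^{j}(0) \Big\|_{L^{2}}^{2} = \sum_{j > K} M(\phi^{j}(0)).
\end{equation}
\end{theorem}

\emph{Proof:} To avoid repeated extractions, we take all limits in $n$ along a fixed nonprincipal ultrafilter. A sequence is called bounded if it is bounded on a set in the ultrafilter.

\textbf{Step 1, the scales:} Write $b_{\tau}^{n}$ and $D_{\tau}^{n}$ for the quantities of $\S 3$ at time $t_{n}$. By $(\ref{beta})$, $\sum_{\tau} (b_{\tau}^{n})^{\beta} \lesssim 1$. By $(\ref{dd2})$ and $(\ref{late})$,
$$\lim M(w_{n}) = \lim \sum_{\tau} D_{\tau}^{n}.$$
List distinct scales $\tau_{n}^{1}, \tau_{n}^{2}, \ldots$ in decreasing order of $b_{\tau}^{n}$. The $i$-th value is $O(i^{-1/\beta})$, which is summable. So the limit above equals $\sum_{i} \lim D_{\tau_{n}^{i}}^{n}$. Moreover, any dyadic sequence $\tau_{n}$ with $\lim b_{\tau_{n}}^{n} > 0$ agrees with some $\tau_{n}^{i}$ on a set in the ultrafilter.

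Call two such sequences equivalent if their ratio is bounded above and below, and choose a representative $(\tau_{n})$ of each of the countably many classes. Regrouping the series gives
\begin{equation}\label{classes}
\lim M(w_{n}) = \sum_{(\tau_{n})} \ \sum_{\sigma \in 2^{\mathbf{Z}}} \lim D_{\sigma \tau_{n}}^{n}, \qquad \sum_{(\tau_{n})} \ \sum_{\sigma \in 2^{\mathbf{Z}}} \lim b_{\sigma \tau_{n}}^{n} < \infty.
\end{equation}
By the second bound in $(\ref{beta})$, each representative satisfies $\tau_{n} \lesssim \ell_{n}$.

\textbf{Step 2, weak limits at one scale:} Fix a representative. Translate and rescale so that $t_{n} = 0$ and $\tau_{n} = 1$, keeping the notation $(z_{n}, f_{n})$. Call sequences $h = (h_{n})$ and $h' = (h_{n}')$ in $H$ equivalent if $h_{n}^{-1} h_{n}'$ is bounded. Let $\mathcal H$ contain one sequence from each class.

For a bounded sequence $X_{n} \in L^{2}$, let $X^{h}$ be the weak limit of $h_{n}^{-1} X_{n}$. Asymptotic orthogonality gives $\sum_{h \in \mathcal H} M(X^{h}) \leq \lim M(X_{n})$. For spacetime functions $k_{n}$, let $k^{h}$ be the weak limit of $T_{h_{n}}^{-1} k_{n}$ on bounded time intervals.

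Let $\phi^{h}(s)$ be the weak limit of $(T_{h_{n}}^{-1} z_{n})(s)$. Lemma $\ref{cook}$ and Duhamel's formula pass to the limit, so $(\phi^{h}, f^{h})$ is a forced wave. By $(\ref{late})$ and $\tau_{n} \lesssim \ell_{n}$ we have $h_{n}^{-1} z_{n}^{\pm} \wk 0$ in the rescaled variables. Lemma $\ref{cook}$ therefore gives $|\la e^{-is\Delta} \phi^{h}(s), \psi \ra| \lesssim_{\psi, m} |s|^{-1}$ for Schwartz $\psi$. Thus
\begin{equation}\label{norad}
(\phi^{h})^{\pm} = 0.
\end{equation}

We next claim that for a bounded interval $I$ and $1 < q \leq 2$,
\begin{equation}\label{super}
\sum_{h \in \mathcal H} \| k^{h} \|_{L^{q}(I \times \R^{d})}^{2} \leq \lim \| k_{n} \|_{L^{q}(I \times \R^{d})}^{2}.
\end{equation}
Take finitely many $h \in \mathcal H$. To each attach the tube $\{ s \in I, \ |x - y_{n} - 2s\xi_{n}| \leq R \}$, where $y_{n}, \xi_{n}$ are the parameters of $h_{n}$. The intersection of two different tubes has measure tending to zero. Indeed, either their relative velocity diverges, or it is bounded and their relative position diverges. Since $q > 1$, deleting these intersections does not change the weak limits. Lower semicontinuity, followed by $R \rightarrow \infty$, gives $\sum \| k^{h} \|_{L^{q}}^{q} \leq \lim \| k_{n} \|_{L^{q}}^{q}$. This implies $(\ref{super})$ because $q \leq 2$.

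Let $b_{\sigma}^{h}$ and $D_{\sigma}^{h}$ be the quantities of $\S 3$ for $(\phi^{h}, f^{h})$ at time zero. Apply $(\ref{super})$ to the two pieces of a nearly optimal decomposition in the $Y$ norm, and then use Cauchy--Schwarz. This gives, uniformly in $\sigma$,
\begin{equation}\label{superb}
\sum_{h \in \mathcal H} b_{\sigma}^{h} \lesssim \lim b_{\sigma}^{n}.
\end{equation}

\textbf{Step 3, decoupling:} We prove that for bounded intervals $I, I'$ at positive distance,
\begin{equation}\label{decouple}
\lim \la S_{I} f_{n}, S_{I'} f_{n} \ra = \sum_{h \in \mathcal H} \la S_{I} f^{h}, S_{I'} f^{h} \ra.
\end{equation}
Constants in this step may depend on $I$, $I'$ and $m$. Lemma $\ref{bilinear}$ holds for such intervals, with the same proof.

Let $k_{n} = f_{n} 1_{1/L \leq |f_{n}| \leq L}$, $X_{n} = S_{I} k_{n}$ and $W_{n} = S_{I'} k_{n}$. For fixed $L$, the sequence $k_{n}$ is bounded in $L_{t}^{\infty}(L_{x}^{1} \cap L_{x}^{\infty})$. So $X_{n}$ and $W_{n}$ are bounded in $L^{2}$, with $X^{h} = S_{I} k^{h}$ and $W^{h} = S_{I'} k^{h}$.

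Given $\eta > 0$, let $r_{n} = W_{n} - \sum h_{n} W^{h}$, where the sum is over the finitely many $h \in \mathcal H$ with $\| W^{h} \|_{L^{2}} > \eta$. For any sequence $h_{n}' \in H$, the weak limit of $(h_{n}')^{-1} r_{n}$ has norm at most $\eta$. Hence $\lim \sup_{h' \in H} |\la r_{n}, h' \psi_{0} \ra| \leq \eta$. By lemma $\ref{compact}$, $\lim \la X_{n}, r_{n} \ra$ tends to zero with $\eta$. This proves $(\ref{decouple})$ with $k$ in place of $f$.

Finally, the $L_{t}^{\infty} L_{x}^{p}$ bound shows that $f_{n} - k_{n}$ has norm $O(L^{-c/2})$ in $Y(I)$ and in $Y(I')$. By lemma $\ref{bilinear}$, replacing $k$ by $f$ changes the left side of $(\ref{decouple})$ by $O(L^{-c/2})$. By lemma $\ref{bilinear}$, $(\ref{super})$ and Cauchy--Schwarz, the same is true of the right side. Let $L \rightarrow \infty$.

\textbf{Step 4, the mass identity:} By $(\ref{decouple})$, $\lim D_{\sigma}^{n} = \sum_{h} D_{\sigma}^{h}$. By $(\ref{classes})$ and $(\ref{superb})$, $\sum_{\sigma} \sum_{h} b_{\sigma}^{h} < \infty$. So we may exchange the sums and apply $(\ref{dd2})$ to each $\phi^{h}$. In view of $(\ref{norad})$,
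$$\sum_{\sigma} \lim D_{\sigma}^{n} = \sum_{h \in \mathcal H} \sum_{\sigma} D_{\sigma}^{h} = \sum_{h \in \mathcal H} M(\phi^{h}(0)).$$
Now undo the rescaling, and enumerate the pairs $((\tau_{n}), h)$ for which $\phi^{h}(0) \neq 0$. This defines $\phi^{j}$ and $g_{n}^{j}$. Sequences from different classes of scales are asymptotically orthogonal, as are different sequences from the same class. By $(\ref{classes})$,
$$\lim M(w_{n}) = \sum_{j} M(\phi^{j}(0)).$$
By $(\ref{late})$, $(g_{n}^{j})^{-1} w_{n} \wk \phi^{j}(0)$. Expanding the square gives $(\ref{exhaust})$.

By the equicontinuity in lemma $\ref{cook}$, it suffices to check $(\ref{wl})$ at rational times and against countably many test functions. So the conclusions amount to countably many limits along the ultrafilter. They all hold along a single subsequence. $\Box$

\emph{Proof of theorem $\ref{uniform}$:} Suppose the theorem fails for some $m, \epsilon$. Then for each $n$ there is a solution $u_{n}$ of mass at most $m$ for which the set in the theorem, with $R = n$, has upper density larger than $\epsilon$. By theorem $\ref{average}$ there is $A = A(m,\epsilon,d)$ such that this set contains times arbitrarily close to $T_{n}$ at which $\N_{n} \leq A$.

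Choose such a time $t_{n}$ for which the quantities in $(\ref{late})$, with $K = n$, are at most $1/n$. By theorem $\ref{linear}$, along a subsequence $w_{n}$ is within $\epsilon/2$ of $\sum_{j \leq K} g_{n}^{j} \phi^{j}(0)$ for some fixed $K$. Approximate each $\phi^{j}(0)$ by a finite linear combination of functions $h \psi_{0}$. Then $w_{n}$ is within $\epsilon$ of $\mathcal A_{R}$ for a fixed $R$, a contradiction. $\Box$

\textbf{Remark:} This proof applies to all forced waves whose forcing is supported in $[0,T)$. In particular it applies to $iz_{t} + \Delta z = Vz$ with $z \in L_{t}^{\infty} L_{x}^{2}$ and an arbitrary $V \in L_{t}^{\infty} L_{x}^{d/2}$.

\textbf{Remark:} For general forced waves the exceptional times do occur. Let $\psi$ be Schwartz with $\hat{\psi}$ supported in $1 < |\xi| < 2$, and let $\chi \in C_{0}^{\infty}(\R)$ equal one near zero. Then
$$z(t) = n^{-1/2} \sum_{j = 1}^{n} \chi(4^{j} t) \, e^{it\Delta} \big[2^{jd/2} \psi(2^{j} \cdot) \big]$$
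is a forced wave of size $O(1)$, with $z^{\pm} = 0$ and $M(z(0)) = M(\psi)$. However, $\sup_{g} |\la z(0), g \psi_{0} \ra| \lesssim n^{-1/2}$.

\section{$i \phi_{t} + \Delta \phi = F(\phi)$}
We now prove theorem $\ref{main}$. Take $E = \{ \N > A \}$ with $A$ large, and apply theorems $\ref{average}$ and $\ref{linear}$ to the forced wave $u$. By weak convergence and conservation of mass,
$$M(u(t) - e^{it\Delta} u_{+}) \rightarrow M(u_{0}) - M(u_{+}).$$
So $(\ref{exhaust})$ gives $(\ref{res})$ and $(\ref{massid})$. It remains to show that $f^{j} = F(\phi^{j})$. This needs an argument, because the rescaled solutions obey no uniform Strichartz bounds.

Fix $j$ and drop it from the notation. Put $z_{n} = T_{g_{n}}^{-1}[u(t_{n} + \cdot)]$. Passing to a subsequence, the limits
$$s_{-} = -\lim t_{n}/\lambda_{n}^{2} \in [-\infty, 0), \qquad s_{+} = \lim (T - t_{n})/\lambda_{n}^{2} \in (0, \infty]$$
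exist. Outside $[s_{-}, s_{+}]$ we have $f = 0$, and hence also $\phi = 0$, since $\phi^{\pm} = 0$. On compact subintervals of $(s_{-}, s_{+})$, $z_{n}$ solves $(\ref{nls})$ for large $n$. Since $1 + 4/d < 2$, the following lemma and the mass bound give $F(z_{n}) \rightarrow F(\phi)$ in $L_{loc}^{1}$ there, which completes the proof.

\begin{lemma}
For every compact interval $I \subset (s_{-}, s_{+})$ and every ball $B$, $z_{n} \rightarrow \phi$ in $L^{1}(I \times B)$.
\end{lemma}

\emph{Proof:} For fixed $R$, $P_{\leq R} z_{n} \rightarrow P_{\leq R} \phi$ pointwise and boundedly. So if the lemma fails, there are a subsequence, $R_{n} \rightarrow \infty$, and $\delta > 0$ such that
\begin{equation}\label{bad}
\| P_{> R_{n}} z_{n}(s) \|_{L^{1}(B)} \geq \delta
\end{equation}
on a subset of $I$ of measure at least $\delta$. We show that most $s \in I$ have two further properties.

\textbf{Few active scales:} Write $t = t_{n} + \lambda_{n}^{2} s$ and suppose that $I \subset [-S,S]$. For $s \in I$ we have $\ell(t) \sim \ell(t_{n})$. By $(\ref{sum})$, the scales $\tau \leq S \lambda_{n}^{2}$ contribute $O(1)$ to $\int_{I} \N(t_{n} + \lambda_{n}^{2} s) ds$. For larger scales $\theta_{\tau}(t) \lesssim \theta_{2\tau}(t_{n})$, so they contribute $O(1 + \N(t_{n}))$. Hence
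\begin{equation}\label{near}
\int_{I} \N(t_{n} + \lambda_{n}^{2} s) ds \lesssim 1.
\end{equation}

\textbf{No fast wave packets:} For $\chi \in C_{0}^{\infty}(\R^{d})$ let
$$a_{n}^{\chi}(s) = \sup_{|\xi| \geq R_{n}^{1/2}} |\la z_{n}(s), e^{ix \cdot \xi} \chi \ra|.$$
Divide $I$ into intervals of length at most $\eta$. On each, replace $z_{n}$ by the free wave that agrees with it at the left endpoint. By lemma $\ref{cook}$ this changes $a_{n}^{\chi}$ by $O_{\chi}(\eta)$. For a free wave, split the frequencies with $P_{\leq N}$, where $N = R_{n}^{1/2}/4$. The low frequencies contribute $o(1)$, and the high frequencies contribute $O(R_{n}^{-1/4})$ in $L_{s}^{2}$ by $(\ref{smooth})$. Letting $n \rightarrow \infty$ and then $\eta \rightarrow 0$,
\begin{equation}\label{fast}
\| a_{n}^{\chi} \|_{L^{2}(I)} \rightarrow 0.
\end{equation}

By $(\ref{near})$ and $(\ref{fast})$ we can choose $s_{n} \in I$ satisfying $(\ref{bad})$ such that $\N$ is bounded at the times $t_{n}' = t_{n} + \lambda_{n}^{2} s_{n}$, and $a_{n}^{\chi}(s_{n}) \rightarrow 0$ for a countable dense set of $\chi$. The last property then holds for every $\chi \in L^{2}$.

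Since $t_{n}' \rightarrow T$, theorem $\ref{linear}$ applies at these times. Thus, along a subsequence and up to an arbitrarily small $L^{2}$ error, $z_{n}(s_{n})$ is the sum of the rescaled radiation and finitely many terms $\gamma_{n} \psi$. Here $\gamma_{n} \in G$ and $\gamma_{n}^{-1} z_{n}(s_{n}) \wk \psi$. We check that $P_{> R_{n}}$ applied to each piece tends to zero in $L^{1}(B)$.

This is true of any sequence that is bounded in $L^{2}$ and tends to zero in $L_{loc}^{1}$, because the kernel of $P_{\leq R_{n}}$ is a rapidly decaying approximate identity. That covers the radiation, by $(\ref{late})$. It also covers $\gamma_{n} \psi$, unless the scale of $\gamma_{n}$ has a finite nonzero limit and its position converges.

In that remaining case let $\xi_{n}$ be the frequency of $\gamma_{n}$, and pass to a further subsequence. If $|\xi_{n}| \leq R_{n}^{1/2}$, then $P_{> R_{n}} \gamma_{n} \psi \rightarrow 0$ in $L^{2}$. If $|\xi_{n}| > R_{n}^{1/2}$, then $\psi = 0$, because $a_{n}^{\chi}(s_{n}) \rightarrow 0$ for all $\chi$.

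This contradicts $(\ref{bad})$. The lemma and theorem $\ref{main}$ are proved. $\Box$

\section{Weak Solutions}
\emph{Proof of theorem $\ref{weak}$, part 1:} Let $\epsilon = \epsilon(d) > 0$ be small. Since $z$ is continuous at $t_{0}$, we can choose $\Lambda$ large and an open interval $I \ni t_{0}$ so that
$$V = \mu |z|^{4/d} 1_{|z| > \Lambda} 1_{I}(t) \quad \text{satisfies} \quad \| V \|_{L_{t}^{\infty} L_{x}^{d/2}} \leq \epsilon.$$
Let $Z = \chi(t) z$, where $\chi \in C_{0}^{\infty}(I)$ equals one near $t_{0}$. Then $iZ_{t} + \Delta Z = VZ + f_{0}$, where $f_{0} \in L_{t,x}^{2}$ has compact support in time. We first show that $Z \in L_{t}^{2} L_{x}^{r_{0}}$.

For a function $W$ on $\R \times \R^{d}$ define
$$\omega_{W}(\sigma) = \| e^{-i\sigma \Delta} W(t + \sigma) - W(t) \|_{L_{t,x}^{2}}, \qquad A_{\tau} W(t) = \frac{1}{\tau} \int_{0}^{\tau} e^{-i\sigma \Delta} W(t + \sigma) d\sigma.$$
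Minkowski's inequality and $(\ref{str})$, applied on time intervals of length $\tau$, give the case $r = 2^{\ast}$ of
\begin{equation}\label{A}
\| A_{\tau} W \|_{L_{t}^{2} L_{x}^{r}} \lesssim \tau^{-\frac{d}{2}(\frac{1}{2} - \frac{1}{r})} \| W \|_{L_{t,x}^{2}}, \qquad 2 \leq r \leq 2^{\ast}.
\end{equation}
The case $r = 2$ is immediate, and the others follow by H{\"o}lder's inequality. Also,
\begin{equation}\label{tele}
A_{\tau} Z - A_{2\tau} Z = \tfrac{1}{2} A_{\tau} \big( Z - e^{-i\tau \Delta} Z(\cdot + \tau) \big).
\end{equation}
For $k \geq 0$ let $y_{k} = 2^{k/2} \sup_{0 < \sigma \leq 2^{-k}} \omega_{Z}(\sigma)$. Below, $C$ depends only on $d$, while $C_{z}$ may depend on $z$. Fix $\tau = 2^{-k}$. By $(\ref{A})$ and $(\ref{tele})$,
$$\| Z - A_{\tau} Z \|_{L_{t,x}^{2}} \leq \tau^{1/2} y_{k}, \qquad \| A_{\tau} Z \|_{L_{t}^{2} L_{x}^{2^{\ast}}} \leq C_{z} + C \sum_{i \leq k} y_{i}.$$
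Let $W_{2}$ be the solution with forcing $V A_{\tau} Z + f_{0}$ that vanishes in the distant past. By the dual of $(\ref{str})$, $W_{2}$ is bounded and continuous in $L^{2}$. The same estimate on each interval $[t, t + \sigma]$ gives
\begin{equation}\label{W2}
\omega_{W_{2}}(\sigma) \leq \sigma^{1/2} \Big( C_{z} + C \epsilon \sum_{i \leq k} y_{i} \Big), \qquad \sigma \leq 1.
\end{equation}
The difference $W_{1} = Z - W_{2}$ is a forced wave. Its forcing $V(Z - A_{\tau} Z)$ has norm at most $\epsilon \tau^{1/2} y_{k}$ in $L_{t}^{2} L_{x}^{p}$. Write an increment of length $2\sigma$ as the sum of two increments of length $\sigma$, and bound the cross term by theorem $\ref{homog}$. We get
\begin{equation}\label{W1}
2 \omega_{W_{1}}(\sigma)^{2} \leq \omega_{W_{1}}(2\sigma)^{2} + C \epsilon^{2} \tau y_{k}^{2}.
\end{equation}
Combining $(\ref{W2})$ and $(\ref{W1})$ for $\sigma \leq \tau/2$,
$$y_{k + 1} \leq y_{k} + C \epsilon \sum_{i \leq k} y_{i} + C_{z}.$$
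Put $\alpha = \frac{d}{2}(\frac{1}{2} - \frac{1}{r_{0}}) < \frac{1}{2}$, and fix $0 < \delta < \frac{1}{2} - \alpha$. If $\epsilon$ is small, induction gives $y_{k} \lesssim_{z} 2^{\delta k}$. By $(\ref{A})$, the differences $(\ref{tele})$ are then $O(\tau^{1/2 - \alpha - \delta})$ in $L_{t}^{2} L_{x}^{r_{0}}$, which is summable. Since $A_{\tau} Z \rightarrow Z$ in $L_{t,x}^{2}$, we conclude that $Z \in L_{t}^{2} L_{x}^{r_{0}}$.

Now let $\tilde{z}$ be the strong solution with $\tilde{z}(t_{0}) = z(t_{0})$, and let $\zeta = z - \tilde{z}$. On a short interval $I' \ni t_{0}$ we have $\zeta \in L_{t}^{2} L_{x}^{r_{0}}$, and
$$|F(z) - F(\tilde{z})| \leq (V_{1} + V_{2}) |\zeta|, \qquad \| V_{1} \|_{L_{t}^{\infty} L_{x}^{d/2}} \leq C\epsilon, \qquad V_{2} \in L_{t}^{\infty}(L_{x}^{d/2} \cap L_{x}^{\infty}).$$
Estimate the $V_{1}$ term by $(\ref{exotic})$, and place the $V_{2}$ term in $L_{t}^{1} L_{x}^{2}$. This gives
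$$\| \zeta \|_{L_{t}^{2} L_{x}^{r_{0}}(I' \times \R^{d})} \leq (C\epsilon + C_{z} |I'|^{1/2}) \| \zeta \|_{L_{t}^{2} L_{x}^{r_{0}}(I' \times \R^{d})}.$$
So $\zeta = 0$ near $t_{0}$. $\Box$

\emph{Proof of theorem $\ref{weak}$, part 2:} Let $\Sigma$ be the relatively closed set of times near which $z$ is not strong, and suppose that it is nonempty. The function $M(z(t))$ is lower semicontinuous. By Baire's theorem, its restriction to $\Sigma$ is continuous at some $t_{0} \in \Sigma$. Together with weak continuity, this shows that $z|_{\Sigma}$ is continuous in $L^{2}$ at $t_{0}$.

Take $t \notin \Sigma$, and consider the component of the complement of $\Sigma$ that contains $t$. Let $a \in \Sigma$ be its endpoint lying between $t_{0}$ and $t$; possibly $a = t_{0}$. On this component $z$ is strong, and by theorem $\ref{dodson}$ it agrees there with a global strong solution. By weak continuity that solution equals $z(a)$ at time $a$.

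As $t \rightarrow t_{0}$ we have $a \rightarrow t_{0}$ and $z(a) \rightarrow z(t_{0})$. Theorem $\ref{local}$ then gives $z(t) \rightarrow z(t_{0})$. So $z$ is continuous at $t_{0}$, and part 1 contradicts $t_{0} \in \Sigma$. $\Box$

\emph{Proof of corollary $\ref{gap}$:} Suppose that $\phi$ satisfies the hypothesis of part 2 of theorem $\ref{weak}$. Then $\phi$ is strong, so $e^{-it\Delta} \phi(t)$ converges in $L^{2}$ by theorem $\ref{dodson}$. The limit is zero, and hence $\phi = 0$ by conservation of mass. This proves the first two claims.

Next, $\phi$ is continuous in $L^{2}$ at every continuity point of the lower semicontinuous function $M(\phi(t))$. These points are dense, and they fill the line when the mass is constant. The remaining claims follow from part 1 of theorem $\ref{weak}$. $\Box$

\end{document}
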